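\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\dbar}{{\overline\partial}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Lang's conjecture and isoperimetry]{Lang's hyperbolicity conjecture under a quadratic isoperimetric inequality}
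\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex projective variety, of any dimension, all of whose subvarieties are of general type. We show that no nonconstant entire curve in $X$ satisfies a quadratic isoperimetric inequality. It follows that $X$ is Kobayashi hyperbolic, as Lang conjectured, whenever it is finite over an aspherical projective manifold whose fundamental group has at most quadratic Dehn function, or over a projective manifold that is K\"ahler non-elliptic. In particular, the conjecture holds for all projective manifolds having the homotopy type of a compact nonpositively curved space.
\end{abstract}

\maketitle

\section*{Introduction}

In this paper we prove Lang's hyperbolicity conjecture for a class of projective varieties of arbitrary dimension. The conjecture \cite{La} predicts that a projective variety is Kobayashi hyperbolic if all its subvarieties are of general type. (Subvarieties are always irreducible and of positive dimension, and include the variety itself.) For subvarieties of abelian varieties this follows from a theorem of Green \cite{Gre}. Shiffman and Zaidenberg \cite{SZ} used Green's method to show that rational and elliptic curves are the only obstructions to the hyperbolicity of the symmetric square of a curve, and obtained from this hyperbolic surfaces in $\PP^3$. The conjecture is also known for varieties with a large reductive local system \cite{CDY}. For surfaces, McQuillan \cite{MQ} treated the case $c_1^2>c_2$, and Guo, Hou and Xie \cite{GHX2} have just settled the general case. The same authors \cite{GHX1} proved that almost every hypersurface of degree at least $2n-2$ in $\PP^n$ is hyperbolic when $n$ is large. In the converse direction, hyperbolic compact K\"ahler manifolds are shown in \cite{OA} to have ample canonical bundle. Lang's conjecture itself is open in every dimension $\ge3$.

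Our hypothesis is isoperimetric. Given a holomorphic map $f:\C\to X\subset\PP^N$, let $A(U)$ and $\ell(\gamma)$ be the area of a domain $U\subset\C$ and the length of a path $\gamma$ in the metric pulled back by $f$. We call $f$ {\it isoperimetric} if there is a constant $C_0$ such that
\begin{equation}\label{Q}
A(U)\le C_0\,(1+\ell(\partial U))^2
\end{equation}
for all piecewise smooth Jordan domains $U$. The main result (Theorem \ref{main}) states that {\it a projective variety all of whose subvarieties are of general type carries no nonconstant isoperimetric entire curve.}

Duval \cite{Du} showed that hyperbolicity is equivalent to a {\it linear} isoperimetric inequality for holomorphic discs. Such an inequality holds on Gromov's K\"ahler hyperbolic manifolds \cite{Gro}, for instance on K\"ahler manifolds with the homotopy type of a compact negatively curved manifold. The quadratic inequality corresponds to nonpositive curvature. It holds on abelian varieties, so it does not imply hyperbolicity by itself. We deduce Lang's conjecture for aspherical projective manifolds whose fundamental group has at most quadratic Dehn function, such as a CAT(0) or an automatic group. We also deduce it for the projective manifolds that are K\"ahler non-elliptic in the sense of Jost--Zuo and Cao--Xavier \cite{JZ,CX}, and for all varieties finite over manifolds of either kind (Theorem \ref{lang}). No linear representation of the fundamental group is assumed, and the K\"ahler metric need not satisfy any curvature condition. We do not prove the conjecture in general; see Remark \ref{limits}.

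In \S\ref{sec-stat} we replace an isoperimetric curve by a random entire curve whose law is invariant under translations. Its coordinates generate a differential field with a product formula. In \S\ref{sec-slopes} we study slopes of vector bundles over this field. In \S\ref{sec-jets} we prove an inequality for jets that is valid whatever differential equations the curve satisfies (Proposition \ref{morse}). When the Zariski closure of the curve is of general type, it yields a meromorphic function, rational in the jets, whose residues have positive mean (Theorem \ref{residues}). In \S\ref{sec-growth} we use (\ref{Q}) again to show that the integrals of this function over discs grow polynomially, which forces the mean to vanish. The conclusions are drawn in \S\ref{sec-hyp}.

Several ideas come from earlier work. The use of residues of the Bott connection against the positivity of the canonical bundle goes back to \cite{MQ}. The count of jet differentials is Demailly's \cite{De}, in the algebraic form due to Cadorel \cite{Ca}. We combine it with a leading coefficient argument in the style of Faltings and W\"ustholz \cite{FW}. For surfaces, measured families of leaves in jet spaces are used in \cite{GHX2}, and a relative of Proposition \ref{morse} appears in \cite[\S2]{GHX3}. Proposition \ref{vertical} adapts the algebraization arguments of \cite{BM,Bo,CP}. The saturation of lattices in \S\ref{sec-jets} is that of G\'erard and Levelt \cite{GL}. For invariant measures on spaces of Brody curves, see \cite{Ts}.

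\section{Stationary entire curves}\label{sec-stat}

In \S\S\ref{sec-stat}--\ref{sec-growth}, $X\subset\PP^N$ is a projective variety without rational curves, and the constant $C_0$ in (\ref{Q}) is fixed. The class of isoperimetric curves is then closed under affine changes of the variable and under locally uniform limits. We write $|f'|$ for the Fubini--Study norm of the derivative, $D(z,\rho)$ for a Euclidean disc, $D_R=D(0,R)$, and $A(z,\rho)=A(D(z,\rho))$. The word {\it measure}, applied to a subset of $\C$, refers to Lebesgue measure.

\begin{lem}\label{basic}
{\rm (a)} There are $M_0,\beta>0$ such that, if $f$ is isoperimetric and $A(z,\rho)\ge M_0$, then $\ell(\partial D(z,\rho))^2\ge2\pi\beta A(z,\rho)$ and
\begin{equation}\label{reverse}
A(z,\rho')\ge(\rho'/\rho)^\beta A(z,\rho)\qquad\mbox{for }\rho'\ge\rho\,.
\end{equation}

{\rm (b)} Holomorphic maps from a disc to $X$ with uniformly bounded area form a normal family.
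\end{lem}

\begin{proof}
The first inequality in (a) follows from (\ref{Q}). The second follows from the first, because $2\pi\rho\,\partial_\rho A(z,\rho)\ge\ell(\partial D(z,\rho))^2$. If (b) failed, Brody's reparametrization \cite{Br} would give a nonconstant entire curve of finite area, and hence a rational curve.
\end{proof}

A {\it stationary curve} is a random holomorphic map $f:\C\to X$ whose law is invariant under the translations of $\C$. Its {\it energy} is $\E|f'(0)|^2$. Let $\cS$ be the class of ergodic stationary curves which have finite positive energy and are almost surely isoperimetric.

\begin{lem}\label{extract}
Let $f_j$ be isoperimetric entire curves, and suppose that their areas satisfy
$$A_j:=A(z_j,\rho_j)\to\infty\,,\qquad A_j\le\Lambda\,A(z_j,\rho_j/2)$$
with $\Lambda$ fixed. Put $s_j=\sqrt{A_j}/\rho_j$, and let $\zeta_j$ be uniformly distributed in $D(z_j,\rho_j)$. Then a subsequence of $g_j(z)=f_j(\zeta_j+z/s_j)$ converges in law to a stationary curve $g$ of finite positive energy. Almost all nonconstant ergodic components of $g$ belong to $\cS$.
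\end{lem}

\begin{proof}
Fix $t>0$. With probability tending to $1$ we have $D(\zeta_j,t/s_j)\subset D(z_j,\rho_j)$. By Fubini's theorem, the integral over this event of the area of $g_j|_{D_t}$ is at most $t^2$. Thus the laws are tight, by Lemma \ref{basic}(b). Any limit $g$ is stationary since $s_j\rho_j\to\infty$. We have $\E|g_j'(0)|^2=1/\pi$, and by Lemma \ref{basic}(a)
$$\E|g_j'(0)|\ge\frac1{\pi\rho_j\sqrt{A_j}}\int_{\rho_j/2}^{\rho_j}\ell(\partial D(z_j,t))\,dt\ge\sqrt{\frac{\beta}{2\pi\Lambda}}\,.$$
The first moments converge, because the second moments are bounded. The lemma follows.
\end{proof}

\begin{cor}\label{nonempty}
If $X$ carries a nonconstant isoperimetric entire curve, then $\cS\ne\emptyset$.
\end{cor}

\begin{proof}
By Brody's reparametrization we may assume that the derivative is bounded. Then $A(0,R)$ tends to infinity and is $O(R^2)$. Hence $A(0,R)\le5A(0,R/2)$ for arbitrarily large $R$, and Lemma \ref{extract} applies.
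\end{proof}

Assume from now on that $\cS\neq\emptyset$. Let $J_k$ denote the space of parametrized $k$-jets. A {\it jet polynomial} $Q$ is a section of the pull-back of some $\cO(l)$ to some $J_k\PP^N$. It is a finite sum $\sum Q_w$ of parts of weight $w$, a $j$-th derivative having weight $j$. Evaluating on the jets of $f$ gives a holomorphic section $Q(f)$ of $f^*\cO(l)$.

For $f\in\cS$, let $\Sigma(f)\subset J_\infty\PP^N$ be the Zariski closure of the set of jets of $f$. Let $\Sigma^*(f)$ be the Zariski closure of the jets of all the curves $f(cz)$, $c\in\C^*$. By ergodicity these sets are almost surely constant, since the jet polynomials in a given finite-dimensional space that vanish on $f$ form a translation invariant random subspace. They are differential subvarieties, so they satisfy the descending chain condition by the Ritt--Raudenbush theorem \cite{Ko}.

{\it We fix $f\in\cS$ such that $\Sigma^*=\Sigma^*(f)$ is minimal and, subject to this, $\Sigma=\Sigma(f)$ is minimal.} Discarding an invariant null set, we may assume that every sample of $f$ is isoperimetric, has jets dense in $\Sigma$, and satisfies $A(0,R)=O(R^2)$.

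A {\it place} is a pair $v$ consisting of a sample and a point $z\in\C$. Let $n(v)$ be a measurable function which is unchanged under simultaneous translation of the sample and the point, and which has discrete support on each sample. Its {\it mean} $\langle n\rangle$ is the expectation of its sum over $z$ in a half-open unit square. If $n\ge0$ and $\langle n\rangle=0$, then $n$ vanishes identically on almost every sample.

\begin{lem}\label{stokes}
Let $a$ be a meromorphic function depending measurably and equivariantly on $f$, with simple poles and real residues. Suppose that $\langle(\Res a)^-\rangle<\infty$, and that almost surely $\int_{D_R}|a|$ has polynomial growth. Then $\langle\Res a\rangle=0$.
\end{lem}

\begin{proof}
Fix a typical sample and put $G(R)=R^3+\int_{D_R}|a|$. There are $R_j\to\infty$ with $G(4R_j)=O(G(R_j))$. The functions $a_j(z)=R_j^2\,a(R_jz)/G(R_j)$ are bounded in $L^1(D_4)$. By the ergodic theorem they tend to $0$ in measure, and the negative parts of the real measures $\dbar a_j$ have bounded mass on $D_4$. Testing against a cut-off function, we see that $|\dbar a_j|$ has bounded mass on $D_3$. Hence $(a_j)$ is precompact in $L^1(D_2)$, and so it tends to $0$ there.

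In particular $G(R_j)\sim R_j^3$. Therefore, for a test function $\psi\ge0$ on $D_2$,
$$R_j^{-2}\sum_z\psi(z/R_j)\Res_za\longrightarrow0\,.$$
By the ergodic theorem this limit equals $\langle\Res a\rangle\int\psi$, also when the mean is $+\infty$.
\end{proof}

\section{Slopes over the field of a stationary curve}\label{sec-slopes}

Let $\K$ be the function field of $\Sigma$, with its derivation $\partial$. Each sample embeds $(\K,\partial)$ into the field of meromorphic functions with the derivation $d/dz$. Let $Y$ be a smooth projective model of the Zariski closure of $f(\C)$, and put $n=\dim Y\geq1$. Then $\C(Y)$ generates $\K$ as a differential field.

A place $v$ gives a discrete valuation $\ord_v$ on $\K$. Its valuation ring $\cO_v$ satisfies $\partial\cO_v\subset\cO_v$. Differentiating a nonzero element of the maximal ideal, we find $t_v\in\K$ with a simple zero at $v$.

\begin{lem}\label{product}
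If $\phi\in\K^*$, then $\langle|\ord\phi|\rangle<\infty$ and $\langle\ord\phi\rangle=0$. If $\phi\notin\C$, then $\langle|\ord\phi|\rangle>0$.
\end{lem}

\begin{proof}
The meromorphic functions with Nevanlinna characteristic $O(R^2)$ form a differential field which contains the coordinates of $f$. Thus $\phi$ has $O(R^2)$ zeros and poles in $D_R$, and the first assertion follows from the ergodic theorem. The Poisson--Jensen formula gives $\int_{D_R}|\phi'/\phi|=O(R^3)$, so the second follows from Lemma \ref{stokes}. If $\phi$ is nonconstant, then by Picard's theorem $\phi$ or $\phi-1$ has zeros with positive probability. Hence the poles of $\phi$ have positive mean.
\end{proof}

By a {\it bundle} we mean a finite-dimensional $\K$-vector space $E$ with a measurable equivariant family of $\cO_v$-lattices $E_v$. We require that $t_v^{n(v)}E_v^0\subset E_v\subset t_v^{-n(v)}E_v^0$ for some $n(v)\geq0$ of finite mean, where the $E^0_v$ are spanned by a fixed basis. A {\it morphism} is a linear map sending lattices into lattices. Subspaces, quotients, duals and tensor products carry the induced lattices.

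The {\it degree} of $E$ is the mean order of a nonzero element of $\det E$ relative to the lattices $\det E_v$. It is well defined by Lemma \ref{product}. It is additive in exact sequences, and it does not decrease under a bijective morphism. The degrees of the subspaces of $E$ are bounded above and satisfy $\deg(S+S')+\deg(S\cap S')\ge\deg S+\deg S'$. So the usual argument, which does not need discreteness of the degrees, yields a Harder--Narasimhan filtration and the slopes $\mu_{\max}$, $\mu_{\min}$ (cf.\ \cite[Ch.~4]{CM}).

We let $E^{>t}$ be the largest subspace with $\mu_{\min}>t$. It is functorial, and $\mu_{\max}(E/E^{>t})\le t$. If $E\to E'$ is an injective morphism, then
\begin{equation}\label{compare}
\deg E\le\deg E'-(\rk E'-\rk E)\,\mu_{\min}(E')\,.
\end{equation}

A {\it model} is a smooth projective variety $Z$ with a morphism onto $Y$ and an embedding $\C(Z)\subset\K$ over $\C(Y)$. Models form a directed set under domination. Every place has a center on $Z$, so a vector bundle on $Z$ defines a bundle in the above sense. We call such bundles {\it algebraic}. A subspace of an algebraic bundle is algebraic, as one sees by adjoining its Pl\"ucker coordinates to $\C(Z)$ and resolving the map to the Grassmannian. In particular we have the bundle
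$$T_Z=\operatorname{Der}_\C(\C(Z),\K)\,,$$
whose lattice at $v$ consists of the derivations sending the local ring of the center of $v$ into $\cO_v$. Its dual is $\Omega_Z\subset\Omega_{\K/\C}$.

\begin{lem}\label{tensor}
{\rm (a)} The degree of line bundles on a model is given by a real movable class of curves. If $\kappa(Y)>0$, then $\deg K_Y>0$.

{\rm (b)} For algebraic bundles, $\mu_{\max}(E\otimes E')\le\mu_{\max}(E)+\mu_{\max}(E')$.
\end{lem}

\begin{proof}
(a) The degree is nonnegative on effective divisors, and hence on ample ones. So it vanishes on numerically trivial classes and defines an element of the dual of the effective cone. If two sections of a line bundle have nonconstant ratio, its degree is positive by Lemma \ref{product}.

(b) A subspace of $E\otimes E'$ comes from a subbundle on some model $Z$. The inequality holds for sheaves on $Z$ and a movable class \cite[Theorem 4.2]{GKP}. Finally, the degree of a subsheaf of a vector bundle on $Z$ is at most the degree of the corresponding subspace with its induced lattices.
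\end{proof}

The bundle $T_Y$ may have subspaces of positive slope even if $Y$ is of general type, because they need not be defined over $\C(Y)$. The next proposition says that they do not survive on higher models.

\begin{prop}\label{vertical}
Suppose that $Y$ is not uniruled. For every $t>0$ there is a model $Z$ such that the map $T_Z^{>t}\to T_Y$ is zero.
\end{prop}

\begin{proof}
Assume the contrary, and let
$$\fg=\varprojlim T_Z^{>t}\subset\operatorname{Der}_\C(\K)\,.$$
The spaces in this inverse system are finite-dimensional. Hence the image of $\fg$ in any $T_Z$ is the image of $T_{Z'}^{>t}$ for some $Z'$ dominating $Z$. In particular, the image of $\fg$ in $T_Y$ has dimension $s\ge1$.

\smallskip
{\it Step 1: $\fg$ is closed under brackets.} Given $Z$, choose $Z'$ dominating $Z$ on which $T_Z/T_Z^{>t}$ is a quotient vector bundle of the pulled-back tangent bundle. Let $\theta$ be the resulting $1$-form on $Z'$ with values in this quotient. It vanishes on $T_{Z'}^{>t}$. Therefore $d\theta$, computed in local frames, defines a morphism
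$$T_{Z'}^{>t}\otimes T_{Z'}^{>t}\longrightarrow T_Z/T_Z^{>t}\,.$$
By the dual of Lemma \ref{tensor}(b) the source has $\mu_{\min}>2t$, so this morphism is zero. Thus $\theta([D,D'])=-d\theta(D,D')=0$ for $D,D'\in\fg$.

Choose $y_1,\dots,y_s\in\C(Y)$ and $D_1,\dots,D_s\in\fg$ with $D_iy_j=\delta_{ij}$. The kernel $\fh$ of $\fg\to T_Y$ consists of the elements killing all $y_j$. By Step 1 it contains $[D_i,D_j]$ and $[\fh,D_i]$. Hence $\fh$ kills the smallest field $F\supset\C(Y)$ that is stable under the $D_i$, and the $D_i$ commute on $F$. Let $F_0\subset F$ be their field of constants. For a model $Z$ with $\C(Z)\subset F$, the image $W_Z$ of $\fg$ in $T_Z$ has basis $D_1,\dots,D_s$, and
\begin{equation}\label{Wpos}
\mu_{\min}(W_Z)>t\,.
\end{equation}

{\it Step 2: $F$ is finitely generated, of transcendence degree $s$ over $F_0$.} Choose models $Y=Z_0\leftarrow Z_1\leftarrow\cdots$ with fields in $F$ such that $W_{Z_i}$ is a subbundle of the pull-back of $T_{Z_i}$ to $Z_{i+1}$. Let $H$ be very ample on $Y$, and let $V$ be the trivial bundle $\K\otimes H^0(Y,mH)$. Trivializing $H$ rationally, put
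$$V_j=\Bigl\{\sum c_a\otimes h_a\in V:\ \sum c_aD^\alpha h_a=0\ \mbox{ for }|\alpha|<j\Bigr\}\,.$$
The derivatives of order $j$ give an injection
$$V_j/V_{j+1}\longrightarrow\cO(mH)\otimes W_{Z_0}^*\otimes\dots\otimes W_{Z_{j-1}}^*$$
whose image consists of symmetric tensors. This is a morphism. Indeed, at any place $W_{Z_i}$ has a lattice basis of derivations $\delta_i\in\sum FD_a$ that send the local ring on $Z_i$ into the local ring on $Z_{i+1}$. The value of the tensor on $(\delta_0,\dots,\delta_{j-1})$ is $\sum c_a\,\delta_{j-1}\cdots\delta_0h_a$, computed in a local trivialization of $H$. It lies in $\cO_v$ if the $c_a$ do.

Let $r_j=\rk V_j/V_{j+1}$. A quotient of a trivial bundle has nonnegative degree, so (\ref{Wpos}) and Lemma \ref{tensor}(b) give $\sum r_j(m\deg H-jt)\ge0$. Hence the indices $j\le2m\deg H/t$ account for at least half of $\sum r_j$. As $r_j\le\binom{j+s-1}{s-1}$, we get $\sum r_j=O(m^s)$.

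By the Wronskian criterion \cite[Ch.~II, \S1]{Ko}, $\sum r_j$ is the dimension of the $F_0$-span of $H^0(Y,mH)$ in $F$. Thus $\C(Y)$ is algebraic over $F_1(y_1,\dots,y_s)$ for some finitely generated field $F_1\subset F_0$. Then $F_1\C(Y)$ is stable under the $D_i$, so it equals $F$. This completes Step 2.

\smallskip
{\it Step 3.} By \cite[Theorem 1.1]{ADK}, the extension $F/F_0$ is realized by a toroidal morphism $(Z,\Delta_Z)\to(B,\Delta_B)$. Here $Z$ is a model, $B$ is smooth and projective, and the boundaries have simple normal crossings. Let $\cF$ be the foliation by the fibres; generically it is $W_Z$.

Choose finitely many local equations $x$ of the components of $\Delta_Z$ and $b$ of $\Delta_B$, on finite open covers. Let $Z'$ run through an increasing sequence of blow-ups of $Z$ which eventually resolves each of the functions $x^p/b^q$. We claim that for each place $v$ we eventually have
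\begin{equation}\label{inside}
\det W_{Z',v}\subset(\det\cF)_v\,.
\end{equation}
If the center of $v$ does not lie over $\Delta_B$, the morphism is smooth there and (\ref{inside}) is clear. Otherwise $p=\ord_vb>0$, and $x^p/b^q$ with $q=\ord_vx$ is eventually a unit at the center. Any $D\in W_{Z',v}$ kills $b$, so $Dx/x\in\cO_v$. Thus $D$ lies in the lattice of the relative logarithmic tangent bundle. This bundle is a subsheaf of $\cF$, and (\ref{inside}) follows.

The lattices $W_{Z',v}$ decrease. By monotone convergence and (\ref{Wpos}), we get $\deg\det\cF\ge st>0$. So $K_\cF$ is not pseudo-effective. By the theorem of Campana and P\u aun \cite[Theorem 1.1]{CP}, applied to the maximal destabilizing subsheaf of $\cF$, a rational curve tangent to $\cF$ passes through a general point of $Z$. Since $W_Z\to T_Y$ is injective, these curves are not contracted in $Y$. Hence $Y$ is uniruled, a contradiction.
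\end{proof}

\section{Jets and residues}\label{sec-jets}

The derivation $\partial$ acts on $\Omega_{\K/\C}$ by $\partial(\phi\,dy)=\partial\phi\,dy+\phi\,d\partial y$. For a bundle $E$ contained in $\Omega_{\K/\C}$ we put
$$E^{(k)}=E+\partial E+\dots+\partial^kE\,,\qquad E^{(k)}_v=\sum_{j\le k}\cO_v\,\partial^jE_v\,.$$
Then
\begin{equation}\label{mumin}
\mu_{\min}(E^{(k)})\ge\mu_{\min}(E)\,.
\end{equation}
Indeed, consider a morphism from $E^{(k)}$ to a bundle whose maximal slope is less than $\mu_{\min}(E)$. If it kills $E^{(j-1)}$, then its composition with $\partial^j$ is a morphism on $E$, and so it kills $E^{(j)}$. By induction it is zero.

\begin{prop}\label{morse}
For every model $Z$ we have $\limsup_{k\to\infty}k^{-1}\deg\Omega_Z^{(k)}\le0$.
\end{prop}

\begin{proof}
{\it Step 1: coordinates.} Let $F_j$ be the field generated by $\C(Z)$ and its first $j$ derivatives. The transcendence degree of $F_j/F_{j-1}$ is nonincreasing, so it equals some $r\geq0$ for $j\ge j_0$. Let $Z'$ be a model of $F_{j_0}$ dominating $Z$. The inclusion $\Omega_Z^{(k)}\to\Omega_{Z'}^{(k)}$ has bounded corank, so by (\ref{compare}) and (\ref{mumin}) we may replace $Z$ by $Z'$.

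Let $y_1,\dots,y_r$ be a transcendence basis of $F_{j_0}/F_{j_0-1}$. Complete it to \'etale coordinates $y_1,\dots,y_d$ on an affine open set $U\subset Z$. The elements $\partial^jy_a$ with $a\le r$ and $j\ge1$ are algebraically independent over $\C(Z)$. Differentiating minimal polynomials, and shrinking $U$, we get
$$\partial y_b=c_b+\sum_{a\le r}c_{ba}\,\partial y_a\qquad(b>r)$$
with $c_b,c_{ba}\in\cO(U)$. On $J_kU$ introduce, for $1\le j\le k$, the fibre coordinates
$$x_{aj}=y_a^{(j)}\quad(a\le r)\,,\qquad x_{bj}=\Bigl(y_b'-c_b-\sum_ac_{ba}y_a'\Bigr)^{(j-1)}\quad(b>r)\,.$$
The change of coordinates is triangular. If $x_{ij}$ is given weight $j$, it preserves the space of polynomials of weight $\le m$. The jet of $f$ is a point $\xi\in J_kZ(\K)$ which is integral at every place. It is the generic point of the subvariety $\Sigma_k=\{x_{bj}=0,\ b>r\}$.

The bundle $\xi^*\Omega_{J_kZ}$ is an iterated extension of $k+1$ copies of $\Omega_Z$. It has $\Omega_Z^{(k)}$ as a quotient, and the kernel has basis $dx_{bj}$. Order this basis first by $j$ and then by $b$. Let $G_{bj}$ be the successive quotients of the resulting flag, and put $\delta_{bj}=\deg G_{bj}$. Then
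$$\deg\Omega_Z^{(k)}=(k+1)\deg K_Z-\sum_{b>r,\ j\le k}\delta_{bj}\,.$$
Total differentiation induces a nonzero morphism $G_{bj}\to G_{b,j+1}$, so $\delta_{bj}\le\delta_{b,j+1}$. Taking the terms of order $j$ embeds $G_{bj}$ in a quotient of $\Omega_Z$ that does not depend on $j$. Hence $\delta_{bj}$ increases to a finite limit $\delta_b$, and we have to prove that
\begin{equation}\label{goal}
\deg K_Z\le\sum_{b>r}\delta_b\,.
\end{equation}

{\it Step 2: monomials.} Let $\mathcal A$ be the set of exponents $\alpha=(\alpha_{ij})$, $i\le d$, $j\le k$, with $\sum j\alpha_{ij}\le m$. Put
$$a_i=\sum_j\alpha_{ij}\,,\qquad h_k=1+\frac12+\dots+\frac1k\,,\qquad M=\Bigl\lfloor\frac{mh_k}{kd}\Bigr\rfloor.$$
In all estimates we let first $m\to\infty$ and then $k\to\infty$. Choose $\alpha$ uniformly in $\mathcal A$. As $m\to\infty$, the point $(j\alpha_{ij}/m)$ becomes uniformly distributed in a simplex. It is then distributed as $(e_{ij}/S)$, where $S=e_0+\sum e_{ij}$ and the $e$'s are independent standard exponential variables. Therefore
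\begin{equation}\label{conc}
a_i/M\longrightarrow1\quad\mbox{in }L^p\mbox{ for every }p<\infty\,.
\end{equation}

The lower tail is very thin. The sum $\sum_je_{ij}/j$ has the law of the maximum of $k$ exponential variables. So it is at most $u$ with probability $(1-e^{-u})^k\le\exp(-ke^{-u})$. Also, for $0<\eta<1$, the event $S>(1+\eta/2)kd$ has exponentially small probability in $k$. Taking $u=(1-\eta/2)h_k$, we get, for $m\gg k\gg0$,
\begin{equation}\label{tail}
\#\{\alpha\in\mathcal A:\ a_i<(1-\eta)M\ \mbox{ for some }i\}\le\exp(-k^{\eta/3})\,\#\mathcal A\,.
\end{equation}

{\it Step 3: sections.} Let $\cE$ be the vector bundle on $Z$ of functions on $J_kZ$ of weight $\le m$. Choose a smooth blow-up $\pi:\widetilde Z\to Z$ on which $\pi^*\Omega_Z$ has a filtration with line bundle quotients $L_1,\dots,L_d$. Then $\pi^*\cE$ has a filtration with quotients $\bigotimes L_i^{a_i}$, one for each $\alpha\in\mathcal A$. Choose ample divisors $H$ on $Z$ and $\widetilde H$ on $\widetilde Z$ with $\pi^*H-\widetilde H$ effective. Fix $0<\ep<1$. Take $\eta<\ep$ so small that $\frac\ep2\widetilde H+\sum u_iL_i$ is ample whenever all $|u_i|\le\eta$. Put
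$$B=\lfloor\ep M\rfloor H-MK_Z\,,\qquad V=H^0(Z,\cE\otimes\cO(B))\,.$$

The dimension of $V$ is at least the sum over $\alpha$ of $h^0-h^1$ of the divisors $\lfloor\ep M\rfloor\widetilde H+\sum(a_i-M)L_i$. If all $|a_i-M|\le\eta M$, this divisor has $h^1=0$, and its $h^0$ is at least a positive constant times $M^d$. In any case its cohomology has dimension $O((M+\sum a_i)^d)$. By (\ref{conc}),
\begin{equation}\label{many}
\dim V\ge2cM^d\,\#\mathcal A
\end{equation}
with $c>0$ independent of $k$ and $m$.

Let $V'\subset V$ consist of the sections vanishing along $\Sigma_k$ to order greater than $(1+\eta)(d-r)M$. By (\ref{conc}), applied to the monomials in the $x_{ij}$, they lie in a subsheaf of rank $o(\#\mathcal A)$. On $\widetilde Z$ this subsheaf has a nonzero image in only $o(\#\mathcal A)$ of the line bundle quotients. So (\ref{conc}) and the Cauchy--Schwarz inequality give $\dim V'=o(M^d\#\mathcal A)$. Thus by (\ref{many})
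\begin{equation}\label{many2}
\dim V/V'\ge cM^d\,\#\mathcal A\,.
\end{equation}

{\it Step 4: leading exponents.} Expand $P\in V$ as a polynomial in the $x_{ij}$. Its coefficients lie in $H^0(Z,B+Cm(Z\setminus U))$, with $C$ independent of $k$ and $m$. Indeed, total differentiation acts on functions on $Z$ by $\phi\mapsto\vartheta_0\phi+\sum(\vartheta_i\phi)x_{i1}$, with fixed vector fields $\vartheta_i$ regular on $U$. So each differentiation raises the order of the poles by a bounded amount. Hence the coefficients lie in a space of dimension at most $C'm^d$, where $C'$ is also independent of $k$ and $m$.

For $P\ne0$, take the form of lowest degree in the variables $x_{bj}$, $b>r$. Take its lexicographically largest monomial in these variables, later variables being larger. Call the exponent $(\beta_{bj})$ of this monomial the {\it leading exponent} of $P$. Leading exponents define a filtration of $V$, each graded piece of which embeds in the corresponding space of coefficients.

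By (\ref{tail}), the pieces with $\sum_j\beta_{bj}<(1-\eta)M$ for some $b$ have total dimension at most $C'm^d\exp(-k^{\eta/3})\#\mathcal A$. Since $M\ge m/kd$, this is smaller than the bound in (\ref{many2}). So there is $P\in V\setminus V'$ whose leading exponent satisfies
\begin{equation}\label{balanced}
\Bigl|\sum_j\beta_{bj}-M\Bigr|\le2d\eta M\qquad\mbox{for all }b>r\,.
\end{equation}

The section $P$ is regular on the smooth variety $J_kZ$, and $\xi$ is integral. Hence the first nonzero Taylor form of $P$ at $\xi$ is an element of $\cO(B)\otimes\operatorname{Sym}(\xi^*\Omega_{J_kZ})$ that is integral at every place. It involves only the $dx_{bj}$. The leading monomial is unaffected by triangular changes of basis, and its coefficient is nonzero because $\xi$ is the generic point of $\Sigma_k$. So this coefficient is a nonzero integral element of $\cO(B)\otimes\bigotimes G_{bj}^{\beta_{bj}}$. Therefore
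$$0\le\deg B+\sum\beta_{bj}\delta_{bj}\le\ep M\deg H-M\deg K_Z+\sum_b\delta_b\sum_j\beta_{bj}\,.$$
Dividing by $M$, using (\ref{balanced}) and letting $\ep\to0$, we obtain (\ref{goal}).
\end{proof}

Propositions \ref{vertical} and \ref{morse} together give the following statement.

\begin{thm}\label{residues}
Suppose that $\kappa(Y)>0$. Then there is $a\in\K$ which almost surely has only simple poles, with integer residues, and satisfies
$$\langle(\Res a)^-\rangle<\infty\,,\qquad0<\langle\Res a\rangle\le+\infty\,.$$
\end{thm}

\begin{proof}
By Lemma \ref{tensor}(a), the bundle $\cN=\Omega_Y^{>0}$ is nonzero. We first show that
\begin{equation}\label{sublinear}
\deg\cN^{(k)}=o(k)\,.
\end{equation}
Let $t>0$. Since $Y$ is not uniruled, we can choose $Z$ as in Proposition \ref{vertical}. The annihilator $E\subset\Omega_Z$ of $T_Z^{>t}$ contains $\Omega_Y$ and has $\mu_{\min}(E)\ge-t$. For some $j_0$ and all $k$ we have inclusions of vector spaces
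$$\Omega_Y^{(k)}\subset E^{(k)}\subset\Omega_Z^{(k)}\subset\Omega_Y^{(k+j_0)}\,.$$
So $E^{(k)}$ has rank at most $nk+O(1)$, and bounded corank in $\Omega_Z^{(k)}$. By (\ref{compare}) and (\ref{mumin}),
$$0<\deg\cN^{(k)}\le\deg E^{(k)}+tnk+O(1)\le\deg\Omega_Z^{(k)}+tnk+O(1)\,.$$
Since $t$ is arbitrary, Proposition \ref{morse} gives (\ref{sublinear}).

By (\ref{mumin}) and (\ref{sublinear}) the rank of $\cN^{(k)}$ is $o(k)$. So some $\cN^{(k_0)}$ is stable under $\partial$ as a vector space. For $k\ge k_0$ let $l_k(v)$ be the length of $\cN_v^{(k+1)}/\cN_v^{(k)}$. The derivation induces an $\cO_v$-linear surjection from this module onto the next one, so $l_{k+1}\le l_k$. Also $\langle l_k\rangle=\deg\cN^{(k+1)}-\deg\cN^{(k)}$, which decreases to $0$ by (\ref{sublinear}). Hence, on almost every sample and at every point, the lattices $\cN_v^{(k)}$ are eventually equal to a $\partial$-stable lattice $\cN_v^\infty$.

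Let $\Theta$ be a generator of $\det\cN^{(k_0)}$, and define $a\in\K$ by $\partial\Theta=a\Theta$. Write $\Theta=t_v^{e(v)}\Theta_v$, where $\Theta_v$ generates $\det\cN_v^\infty$. Then $a\in e(v)\,\partial t_v/t_v+\cO_v$, so $a$ has at most a simple pole, with residue $e(v)$. Finally, $e(v)$ is at least the order of $\Theta$ relative to $\det\cN_v^{(k_0)}$. The latter function is integrable, with mean $\deg\cN^{(k_0)}>0$.
\end{proof}

\section{Growth of functions of the jets}\label{sec-growth}

To apply Lemma \ref{stokes} to the function of Theorem \ref{residues} we need a polynomial bound for $\int_{D_R}|a|$. Nevanlinna theory bounds only the integral of $\log^+|a|$. We shall see that $a$ can be very large only where $f$ has little area. To cross an annulus through such regions takes many steps, and since the residues are essentially positive, $a$ would have to grow exponentially along the way.

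We begin with two lemmas. The first one is the only place where the minimality of $f$ is used.

\begin{lem}\label{porous}
Let $Q$ be a jet polynomial of weight $\le m$ that does not vanish on $\Sigma$, and let $\gamma>0$. There are $M,c>0$ with the following property. If $A(z,\rho)\ge M$, then $|Q(f)|\ge c\min(1,\rho^{-m})$ on a subset of $D(z,2\rho)$ of measure at least
$$c\,\rho^2\bigl(A(z,\rho)/A(z,2\rho)\bigr)^\gamma\,.$$
\end{lem}

\begin{proof}
We first show that for each $\Lambda$ there are $M,c>0$ such that, if $M\le A(z,\rho)\le\Lambda A(z,\rho/2)$, then $|Q(f)|\ge c\min(1,\rho^{-m})$ on a subset of $D(z,\rho)$ of measure $c\rho^2$. Otherwise there are samples $f_j$ and discs as in Lemma \ref{extract} such that $g_j\to g$ in law and
\begin{equation}\label{small}
|Q(f_j)(\zeta_j)|\big/\min(1,s_j^m)\longrightarrow0\quad\mbox{in probability}\,.
\end{equation}

Omit from $Q=\sum Q_w$ the parts that vanish on $\Sigma^*$. We have
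$$Q(f_j)(\zeta_j)=\sum s_j^w\,Q_w(g_j)(0)\,.$$
The jets of $g$ lie in $\Sigma^*$. By minimality, the nonconstant ergodic components of $g$ have $\Sigma^*(g)=\Sigma^*$. So, almost surely on the event that $g$ is nonconstant, each $Q_w(g)$ is not identically zero. By stationarity it is then nonzero at $0$. If $s_j$ tends to $0$ or $\infty$, one term of the sum dominates, and this contradicts (\ref{small}).

If $s_j\to s\in(0,\infty)$, the jets of $g(sz)$ lie in $\Sigma$. By the minimality of $\Sigma$ they are dense in it when $g$ is nonconstant. So $\sum s^wQ_w(g)(0)\ne0$ with positive probability, which again contradicts (\ref{small}).

For the general case, let $\tau(\zeta)$ be one quarter of the distance from $\zeta\in D(z,2\rho)$ to the boundary circle. Choose $\zeta$ maximizing $\tau(\zeta)^{2/\gamma}A(\zeta,\tau(\zeta))$, and write $\tau=\tau(\zeta)$. The disc $D(\zeta,2\tau)$ is covered by a bounded number of discs $D(\zeta',\tau(\zeta'))$ with $\tau(\zeta')\ge\tau/2$. Hence $A(\zeta,2\tau)\le\Lambda A(\zeta,\tau)$, with $\Lambda$ depending only on $\gamma$. Covering $D(z,\rho)$ in the same way, we get $\tau^{2/\gamma}A(\zeta,\tau)\ge c\rho^{2/\gamma}A(z,\rho)$. Thus $A(\zeta,\tau)\ge cA(z,\rho)$ and $\tau^2\ge c^\gamma\rho^2(A(z,\rho)/A(z,2\rho))^\gamma$. Now apply the first case to $D(\zeta,2\tau)$.
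\end{proof}

\begin{lem}\label{crossing}
There is $b\geq5$ such that, almost surely, for all large $R$, every path from $D_{2R}$ to $\C\setminus D_{(b-1)R}$ has $\ell$-length at least $R$.
\end{lem}

\begin{proof}
Let $d$ be the distance on $\C$ defined by $\ell$. By the subadditive ergodic theorem \cite{Ki}, for each $q\in\C$ the ratio $d(0,tq)/t$ converges almost surely and in mean as $t\to\infty$. The limit $\|q\|$ is translation invariant, hence constant. It is a real seminorm on $\C$.

We claim that it is a norm. If not, we may assume after a rotation that $\|1\|=0$. Given $\ep>0$, there are then $l$ and $l'$ such that the infimum of the lengths of the paths from $0$ to $l$ inside $D_{l'}$ has expectation less than $\ep l$. Let $R$ be a large multiple of $l$. Concatenate such paths, taken polygonal, along the horizontal sides of the rectangle $[0,R]\times[0,\ep R]$, and add the vertical sides. We obtain a loop of expected length at most $C\ep R$, with $C$ independent of $\ep$.

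This loop contains a simple loop surrounding all the points of the rectangle at distance more than $l'$ from its boundary. By the ergodic theorem, these points have area asymptotic to $\ep R^2\,\E|f'(0)|^2$. For small $\ep$ this contradicts (\ref{Q}). So there is $c>0$ with $\|q\|\ge3c$ on the unit circle.

Let $|z|=R$, and choose $q$ in a fixed finite subset of the unit circle with $|z-Rq|<\ep R$. By the ergodic theorem and the Cauchy--Schwarz inequality, some circle about $Rq$ of radius between $\ep R$ and $2\ep R$ has length at most $C\ep R$. Every path from $0$ to $z$ meets this circle, and the circle contains a point $tq$ with $t\ge R$. Hence $d(0,z)\ge2cR-C\ep R\ge cR$ for small $\ep$ and large $R$.

In the same way, some circle about $0$ of radius between $2R$ and $3R$ lies within $d$-distance $CR$ of the origin. A path as in the lemma meets this circle, so its length is at least $c(b-1)R-CR$. It suffices to take $b$ large.
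\end{proof}

For the rest of this section, let $a\in\K$ have only simple poles, with real residues and $\langle(\Res a)^-\rangle<\infty$. Write $a=P/Q$ as a quotient of jet polynomials, and fix a typical sample. Let $R$ be large and let
$$\log R\le\lambda\le R\,.$$
The letters $c,C,\nu$ denote positive constants independent of $R$ and $\lambda$.

By the ergodic theorem, the negative residues in $D_{4bR}$ have sum $O(R^2)$. Also, for each $\ep>0$, $A(z,\ep R)$ is comparable to $R^2$, uniformly for $z\in D_{4bR}$. Lemma \ref{basic} then gives $|f'|\le R^\nu$ on $D_{4bR+1}$. By the Cauchy estimates, $|P(f)|$ and $|Q(f)|$ are at most $R^\nu$ on $D_{4bR}$.

Define $r(z)$ by $A(z,r(z))=\lambda$. This function is $1$-Lipschitz, and $R^{-\nu}\le r(z)=o(R)$ on $D_{3bR}$. Choose a maximal family of points $z_i\in D_{2bR}$ such that the discs $D(z_i,r_i/50)$ are disjoint, where $r_i=r(z_i)$. The {\it cells} $\Delta_i=D(z_i,r_i/20)$ cover $D_{2bR}$, and the discs $D(z_i,r_i/10)$ have bounded overlap.

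Let $M$ be the constant of Lemma \ref{porous} for $\gamma=1$. We call $\Delta_i$ {\it full} if $A(z_i,r_i/8)\ge M$, and {\it empty} otherwise. To measure the area near a point, put
$$m(z)=\max_{r(z)\le\rho\le R}\Bigl(\frac{r(z)}\rho\Bigr)^3A(z,\rho)\,,\qquad w(z)=\sqrt{\lambda/m(z)}\,,$$
and write $m_i$, $w_i$ for the values at $z_i$. We have $A(z_i,\rho)\le C(\rho/r_i)^3m_i$ for $r_i\le\rho\le2R$. From this and (\ref{reverse}) we get, for $z\in D(z_i,3r_i)$,
\begin{equation}\label{neighbour}
r(z)\le4r_i\,,\qquad m(z)\le Cm_i\,,\qquad m_i\ge c\lambda\,(r_i/r(z))^\beta\,.
\end{equation}

\begin{lem}\label{count}
{\rm (a)} At most $CR^2/u$ cells have $m_i\ge u$.

{\rm (b)} If $\lambda=\eta R$ with $\eta>0$ fixed, then the number of empty cells is $o(R)$.

{\rm (c)} Let $G$ be the union of the discs $D(z_i,r_i/8)$ over the full cells. Then $\int_G|a|\le e^{C\lambda}$.
\end{lem}

\begin{proof}
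(a) Let the maximum defining $m_i$ be attained at $\rho_i$. Then $A(z_i,2\rho_i)\le CA(z_i,\rho_i)$. Consider the cells with $\rho_i/r_i\asymp2^j$ and $A(z_i,\rho_i)\asymp2^l$. If $z\in D(z_i,\rho_i)$, then $cA(z,\rho_i)\le2^l\le CA(z,2\rho_i)$. By (\ref{reverse}), $\rho_i$ is determined by $z$ and $l$ up to a bounded factor. So a point lies in at most $C4^j$ of these discs, and there are at most $C4^j2^{-l}R^2$ such cells. Now sum over $j\ge0$ and $2^l\ge c8^ju$.

(b) By (a), it suffices to count the empty cells with $m_i\le\Lambda\lambda$, for an arbitrary fixed $\Lambda$. By (\ref{neighbour}) their discs $D(z_i,r_i)$ have overlap at most $C_\Lambda$. For $\tau,\tau'>0$ put
$$\Phi=|f'|^2\,\mathbf 1_{\{|f'|>1/\tau\}}+\tau^{-2}\,\mathbf 1_{\{|f'|<\tau'\}}\,.$$
If $\pi r_i^2\le\tau^2\lambda/2$, the first term has integral at least $\lambda/2$ over $D(z_i,r_i)$. Otherwise $r_i$ is large, and since the cell is empty, $|f'|<\tau'$ on half of $D(z_i,r_i/8)$. In both cases $\Phi$ has integral at least $c\lambda$ over $D(z_i,r_i)$, with $c$ absolute. By the ergodic theorem, for large $R$ there are at most $C'_\Lambda\,\E\Phi(0)\,R^2/\lambda$ such cells. Finally, $\E\Phi(0)$ is as small as we like if we choose first $\tau$ and then $\tau'$ small.

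(c) Let $\Delta_i$ be full. On $D(z_i,r_i/2)$ write $|Q(f)|=|q|e^{p}$, where $q$ is holomorphic and $p(z)$ is a constant multiple of
$$\int_{D(z_i,r_i/2)}\log\frac{r_i}{|z-\zeta|}\,|f'(\zeta)|^2\,.$$
For $z$ in this disc and $t\le r_i/2$ we have $A(z,t)\le M_0+\lambda(2t/r_i)^\beta$ by (\ref{reverse}), and also $A(z,t)\le R^\nu t^2$. Hence $|p|\le C\lambda$, and so $|q|\le e^{C\lambda}$. By Lemma \ref{porous}, $|q|\ge e^{-C\lambda}$ at some point of $D(z_i,r_i/4)$.

Cartan's minimum modulus estimate now gives a circle about $z_i$, of radius between $r_i/5$ and $r_i/4$, on which $|q|\ge e^{-C\lambda}$. There $|a|\le e^{C\lambda}$. So the residues inside the circle have sum at most $e^{C\lambda}$. The same bound holds for the sum of their absolute values, since the negative ones contribute $O(R^2)$. By Cauchy's formula, $|a|$ has integral at most $e^{C\lambda}$ over $D(z_i,r_i/8)$. There are at most $R^\nu$ cells, and (c) follows.
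\end{proof}

The next estimate is of the Logvinenko--Sereda type. We shall use it with exponential weights, in the manner of Agmon.

\begin{lem}\label{hardy}
There is a constant $C_1$ such that, for every Lipschitz function $\theta:\C\to[0,1]$ supported in $D_{2bR}$,
$$\int\frac wr\,\theta\,|a|\le C_1\int|a|\,|\nabla\theta|+R^\nu\,.$$
\end{lem}

\begin{proof}
For each $\eta>0$ there are $p$ and $C_\eta$ with the following property. Let $B\in L^1(D_3)$, let $\dbar B$ be a finite measure, and let $S\subset D_2$ have measure $\delta>0$. Then
\begin{equation}\label{local}
\int_{D_1}|B|\le\eta\int_{D_3}|B|+C_\eta\,\delta^{-p}\Bigl(\int_{D_3}|\dbar B|+\int_S|B|\Bigr)\,.
\end{equation}
Indeed, after subtracting the Cauchy transform of $\dbar B$ we may assume that $B$ is holomorphic. If $\int_{D_1}|B|=1$ and $\int_{D_3}|B|\le1/\eta$, then by Cartan's estimate $|B|\ge c_\eta\delta^{p-1}$ on $D_2$ outside a set of measure $\delta/2$, for a suitable $p$. This gives (\ref{local}).

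Apply (\ref{local}), rescaled to $D(z_i,3r_i)$, to $B=\theta a$. For $S$ take the subset of $D(z_i,2r_i)$ given by Lemma \ref{porous} with $\gamma=1/(4p)$. Then $|a|\le R^\nu$ on $S$, and $\delta^{-p}\le C_\eta w_i^{-1/2}$. Multiply by $w_i/r_i$ and sum over $i$.

A point $z$ lies in a bounded number of discs $D(z_i,3r_i)$ of each dyadic size. So by (\ref{neighbour}) the sums over the discs containing $z$ satisfy
$$\sum\frac{w_i}{r_i}\le C\,\frac{w(z)}{r(z)}\,,\qquad\sum w_i^{1/2}\le C\,.$$
Also $w/r$ is comparable to $w_i/r_i$ on $\Delta_i$. For small $\eta$ the first term on the right of (\ref{local}) is therefore absorbed, and we obtain
$$\int\frac wr\,|B|\le C\int|\dbar B|+R^\nu\,.$$
Finally, $\dbar B=a\,\dbar\theta+\pi\sum\theta(z)\Res_z(a)\,\delta_z$ has integral zero. So the positive residues contribute to $\int|\dbar B|$ at most $\int|a|\,|\nabla\theta|+CR^2$.
\end{proof}

\begin{prop}\label{growth}
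Almost surely, $\int_{D_R}|a|$ has polynomial growth.
\end{prop}

\begin{proof}
Put $\sigma(R)=\log(2+\int_{D_R}|a|)$. By a {\it crossing} we mean a path in $\overline{D}_{bR}$ from $D_R$ to $\partial D_{bR}$.

A crossing that meets no full cell meets at least $cR$ empty cells. Indeed, each empty cell is surrounded by a circle of radius at most $r_i/8$ and $\ell$-length at most $C\sqrt M$. The discs bounded by these circles cover the crossing. In a minimal chain of them joining its ends, consecutive circles intersect. Since $r_i=o(R)$, Lemma \ref{crossing} applies to a path along these circles.

\smallskip
We first show that $\sigma(R)=o(R)$. Take $\lambda=\eta R$. By Lemma \ref{count}(b), every crossing meets a full cell when $R$ is large. Let $\phi$ be the distance from $D_R$ for the length element $R^{\nu'}\mathbf 1_G|dz|$, where $\nu'$ is so large that a crossing which meets a full cell has length at least $R$. Apply Lemma \ref{hardy} to $\theta=(1-\phi)^+$. We have $w/r\ge R^{-\nu}$, so Lemma \ref{count}(c) gives $\sigma(R)\le C\eta R$. As $\eta$ is arbitrary, $\sigma(R)=o(R)$.

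\smallskip
Now fix $\ep>0$ and take $\lambda=\ep\,\sigma(2bR)+\log R$, so that $\lambda=o(R)$. This time let $\phi$ be the distance from $D_R$ in $D_{2bR}$ for the length element
$$\Bigl(\frac w{2C_1r}+R^{\nu'}\mathbf 1_G\Bigr)|dz|\,.$$
A crossing that meets a full cell has length at least $R$. By Lemma \ref{count}(a), any other crossing meets at least $cR/2$ cells with $m_i\le CR$. So it has length at least $cR\sqrt{\lambda/R}$. Thus for large $R$
$$\phi\ge c\sqrt{\lambda R}\ge\lambda/\ep\ge\sigma(2bR)\qquad\mbox{outside }D_{bR}\,.$$

Apply Lemma \ref{hardy} to $\theta=\psi e^{-\phi}$, where $\psi$ is a cut-off function equal to $1$ on $D_{bR}$, supported in $D_{2bR}$, with $|\nabla\psi|\le1$. We get
$$\int\frac wr\,\theta|a|\le\frac12\int\frac wr\,\theta|a|+C_1R^{\nu'}\int_G|a|+C_1+R^\nu\,.$$
The integral on the left is finite. So by Lemma \ref{count}(c), $\sigma(R)\le C_2\lambda$ for large $R$, with $C_2$ independent of $\ep$. Taking $\ep=1/(4bC_2)$, we obtain
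$$\sigma(R)\le\frac{\sigma(2bR)}{4b}+C_2\log R\,.$$
Iterating this inequality and using $\sigma(R)=o(R)$, we conclude that $\sigma(R)=O(\log R)$.
\end{proof}

\section{Hyperbolicity}\label{sec-hyp}

Theorem \ref{residues} and Proposition \ref{growth} now yield the main result.

\begin{thm}\label{main}
If a complex projective variety $X$ carries a nonconstant isoperimetric entire curve, then it contains a subvariety of positive dimension and of Kodaira dimension at most zero. In particular, if all subvarieties of $X$ are of general type, then every isoperimetric entire curve in $X$ is constant.
\end{thm}

\begin{proof}
We may assume that $X$ has no rational curves. By Corollary \ref{nonempty} we can choose $f$ and $Y$ as in \S\S\ref{sec-stat}--\ref{sec-slopes}. If $\kappa(Y)>0$, Theorem \ref{residues} gives $a\in\K$ with $\langle\Res a\rangle>0$. But $\langle\Res a\rangle=0$ by Proposition \ref{growth} and Lemma \ref{stokes}.
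\end{proof}

\begin{thm}\label{lang}
Let $V$ be a projective manifold with a K\"ahler form $\omega$ satisfying one of the following conditions:

\smallskip\noindent{\rm (a)} $\omega$ vanishes on $\pi_2(V)$, and $\pi_1(V)$ has at most quadratic Dehn function;

\smallskip\noindent{\rm (b)} on the universal cover $\omega=d\alpha$, where $|\alpha|$ grows at most linearly with the distance from a base point (that is, $V$ is K\"ahler non-elliptic).

\smallskip\noindent Let $X$ be a projective variety with a finite morphism to $V$, for instance a subvariety of $V$. If all subvarieties of $X$ are of general type, then $X$ is Kobayashi hyperbolic.
\end{thm}

\begin{proof}
Consider a holomorphic disc in $V$ with boundary of length $\ell$. In case (a), the Filling Theorem \cite{Bri} says that its boundary bounds a Lipschitz disc of area at most $C(1+\ell)^2$. The integrals of $\omega$ over the two discs agree, so the holomorphic disc also has area at most $C(1+\ell)^2$. In case (b), lift the disc so that a boundary point is at bounded distance from the base point. Stokes' theorem then gives the same bound.

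The pull-back to $X$ of an ample bundle on $V$ is ample. So, for a suitable embedding of $X$, the Fubini--Study form differs from the pull-back of a K\"ahler form on $V$ by $dd^c$ of a smooth function. By Stokes' theorem, this changes the area of a disc by at most a constant times its boundary length. Hence every entire curve in $X$ is isoperimetric. By Theorem \ref{main} it is constant, and $X$ is hyperbolic by Brody's theorem \cite{Br}.
\end{proof}

CAT(0) groups and automatic groups have at most quadratic Dehn function \cite{Bri}. Thus we obtain:

\begin{cor}\label{npc}
Let $X$ be an aspherical projective manifold whose fundamental group is {\rm CAT(0)} or automatic. For example, $X$ may be homotopy equivalent to a compact Riemannian manifold of nonpositive sectional curvature. If all subvarieties of $X$ are of general type, then $X$ is Kobayashi hyperbolic.
\end{cor}

In dimension three, the classification theory makes the obstruction as explicit as in \cite{Gre,SZ}.

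\begin{cor}
A smooth projective threefold $V$ satisfying {\rm (a)} or {\rm (b)} is Kobayashi hyperbolic if and only if every morphism from an abelian variety to $V$ is constant.
\end{cor}

\begin{proof}
In both cases $\omega$ vanishes on $\pi_2(V)$, so $V$ has no rational curves. Suppose that $V$ is not hyperbolic. By Theorem \ref{main} and the proof of Theorem \ref{lang}, it has a subvariety $Y$ with $\kappa(Y)\le0$.

If $Y$ is a curve, it is elliptic. If $Y$ is a surface, then $\kappa(Y)=0$, and its minimal model maps regularly to $V$. This model is not a K3 or Enriques surface, since these have ample divisors supported on rational curves. So it is covered by an abelian surface.

If $Y=V$, then $K_V$ is nef, and hence torsion by the abundance theorem for threefolds. By the Beauville--Bogomolov theorem, a finite \'etale cover of $V$ is the product of an abelian variety and a simply connected manifold. The second factor is a point, by the Hurewicz theorem and the vanishing of $\omega$ on $\pi_2(V)$. The converse implication is clear.
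\end{proof}

\begin{rem}\label{limits}
By Theorem \ref{main} and Duval's criterion \cite{Du}, Lang's conjecture for a projective manifold is equivalent to the assertion that its holomorphic discs satisfy a quadratic isoperimetric inequality when all its subvarieties are of general type. We have not proved this assertion without hypotheses such as (a) or (b). In particular, Theorem \ref{lang} does not apply to smooth hypersurfaces in $\PP^n$, $n\geq3$, which are simply connected. The curves that escape the method include those whose area concentrates along lines, as for $(e^z,e^{\sqrt2z})$. For these the limit in Lemma \ref{extract} is constant.
\end{rem}

\end{document}
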